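# Recombination mixes in a bounded number of steps on the square grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recombination chains are the most widely used method for sampling balanced connected partitions of a graph, but no mixing bound has been known for them on grids. We prove that, for any fixed number $k$ of districts, the heat-bath recombination chain on the $N$-vertex square grid mixes in a number of steps independent of $N$, from all but an arbitrarily small fraction of starting plans. The bound is uniform in the population tolerance and includes exact balance. Under exact balance, reversible ReCom mixes from a warm start in $O(N)$ proposals. This gives an approximate sampler for exactly balanced tree-weighted partitions that runs in time $O(N^2\log^2N)$ for fixed $k$ and fixed error. In the previous bounds the exponent grows linearly with $k$. We also determine the number of balanced $k$-forests up to constant factors.

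## 1. Introduction

### 1.1 The chains

Let $G$ be the $n\times n$ grid and $N=n^2$. For a vertex set $U$, let $\tau(U)$ be the number of spanning trees of the induced subgraph. Fix $k\ge2$ and a tolerance $0\le\Delta\le N/(2k)$. A *plan* is an ordered partition $(P_1,\dots,P_k)$ of $G$ into connected *districts* with $\big||P_i|-N/k\big|\le\Delta$. We assume that plans exist. The *spanning tree distribution* on plans is
$$\pi(P)\propto\prod_i\tau(P_i).$$

A recombination step [10] merges two districts and splits their union again. We study two chains that are reversible for $\pi$. Both first choose a uniform pair $\{i,j\}$ and put $U=P_i\cup P_j$.

- The **heat-bath chain** resamples $(P_i,P_j)$ from $\pi$ conditioned on the other districts.
- **Reversible ReCom** [6] draws a uniform spanning tree of $U$. It selects at most one edge, giving probability $1/M$ to each edge whose removal leaves two districts $A,B$ of legal size. It accepts the split with probability $1/|E(A,B)|$ and assigns the labels $i,j$ at random. Here $M$ is an upper bound on the number of such edges. One may always take $M=N$, and $M=1$ if $\Delta=0$.

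If $U$ is disconnected, both chains just randomize the two labels. (The version in [6] has a constant amount of extra laziness, which affects only constants.)

Let $Z(U)=\sum\tau(A)\tau(B)$, summed over the legal ordered splits of a connected set $U$. Reversible ReCom performs the heat-bath update with probability
$$\lambda(U)=\frac{Z(U)}{2M\tau(U)}\tag{1}$$
and otherwise stays put. For disconnected $U$ set $\lambda(U)=1$.

### 1.2 Previous work

Frieze and Pegden [14] observed that the mixing of redistricting chains was supported only by heuristic evidence. They proved a $2^{O(\sqrt N)}$ bound for Glauber dynamics on partitions of the grid into pieces of bounded size. They also proved exponential lower bounds for two pieces on certain subgraphs of the grid.

For recombination, the known mixing results are negative. Charikar, Liu, Liu and Vuong [9] proved exponential lower bounds on subgraphs of the grid. Gold [15] found three-district plans of the full square grid that reversible ReCom needs exponential time to leave. Even irreducibility is known only in special cases, such as $k=3$ with tolerance $\pm1$ (see [5] and the discussion in [2]) and a continuous polygonal model [3]. The 2026 paper [2] reports that these chains have "resisted any mixing time analysis."

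The best provable sampler is that of Cannon, Pegden and Tucker-Foltz [8]. Confirming a conjecture of [9], they showed that when $k\mid n$, a fraction $\Omega_k(N^{-4(k-1)})$ of the $k$-component spanning forests of $G$ are exactly balanced. They obtained an exact sampler with expected running time $O(N^{3k-2}\log N)$. Later work [7] speeds up the two-district subroutine but leaves the dependence on $k$ in the exponent.

### 1.3 Results

A distribution $\mu$ is *$W$-warm* if $\mu\le W\pi$. Distances between distributions are in total variation.

**Theorem A (mixing).** *For all $k\ge2$, $\varepsilon>0$ and $W\ge1$ there are $t_0,n_0$ such that the following hold for every $n\ge n_0$ and every tolerance $0\le\Delta\le N/(2k)$.*

1. *After $t_0$ steps, the heat-bath chain is within $\varepsilon$ of $\pi$ from every $W$-warm start, and also from every starting plan outside a set of $\pi$-measure at most $\varepsilon$.*
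2. *After $t_0MN$ proposals, reversible ReCom is within $\varepsilon$ of $\pi$ from every $W$-warm start.*

In particular, for every fixed $k$, and even under exact balance, recombination moves connect a set of plans of $\pi$-measure $1-o(1)$.

A *$k$-forest* is a spanning forest whose trees are labelled $1,\dots,k$. We call the labels *colours* and write $s(F)$ for the vector of tree sizes. Let $Z_a$ be the number of $k$-forests of $G$ with $s(F)=a$.

**Theorem B (counting).** *Fix $k$ and $\beta>0$. For large $n$, uniformly over integer vectors $a$ with $a_i\ge\beta N$ and $\sum a_i=N$,*
$$Z_a=\Theta\big(\tau(G)\,N^{-(k-1)}\big).$$
*If $k\mid N$, the fraction of $k$-forests that are exactly balanced is $\Theta_k(N^{-2(k-1)})$.*

**Theorem C (sampling).** *For $k\mid N$ and $\Delta=0$, one can sample within distance $\varepsilon$ of $\pi$ in time $O_{k,\varepsilon}(N^2\log^2N)$.*

By Gold's example, some restriction on the start is necessary in Theorem A(2). Our constants depend very badly on $k$ and $\varepsilon$, and the sampler in Theorem C is approximate, whereas that of [8] is exact. We prove no mixing bound for the original non-reversible ReCom chain, whose stationary law is unknown.

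**Outline.** We route a typical plan to one in which $k-1$ districts are disjoint islands in the remaining district. Islands can be moved and resampled independently, which erases all memory of the start. To lose only constant factors along the route, we need matching upper and lower bounds on the number of forests with exactly prescribed sizes. Section 3 proves the upper bound by Fourier analysis, and Section 4 proves the lower bound by steering Wilson's algorithm. Section 5 shows that typical plans have enough room for the route. Sections 6 and 7 construct the route and deduce the theorems.

## 2. Preliminaries

Constants $c,C>0$ may depend on $k$ and on parameters declared fixed. They never depend on $n$, $\Delta$ or the district sizes. Throughout, $n$ is sufficiently large. We use $\ell^\infty$ distances and omit immaterial rounding. The lattice box of radius $R$ about $z$ is $\Lambda(z,R)$, and $\partial\Lambda$ is its boundary cycle. We abbreviate uniform spanning tree to UST and write $R_H$ for effective resistance in $H$.

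We use the following standard facts.

**Wilson's algorithm** [19]. A uniform spanning forest rooted at a set $S$ can be generated by adding loop-erased random walks, called *branches*. Each is stopped on hitting the explored set, which is initially $S$. Starting points may be chosen adaptively. If the roots are coloured, the conditional probability that a vertex gets a given colour is therefore harmonic off the explored set.

**Monotonicity** [12], [17, Chapters 4 and 10]. On common edges, the UST of $H$ is stochastically dominated by the UST of any connected subgraph. It dominates the UST of any graph obtained by identifying vertices. Identifying $u$ and $v$ multiplies the number of spanning trees by $R_H(u,v)$.

**Planar random walk** [16].

- (Beurling estimate.) If a connected set crosses $\Lambda(z,R)\setminus\Lambda(z,b)$, a walk crosses this annulus, in either direction, without hitting the set with probability at most $C(b/R)^c$.
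- With probability bounded below independently of scale, a walk follows any fixed polygonal route to within a fixed relative tolerance, and can close a loop around a given point. Likewise, the Green function of a fixed rectangle between two fixed interior points is bounded below.
- A harmonic function on $\Lambda(z,R)$ that is bounded by $1$ has increments $O(1/R)$ on $\Lambda(z,R/2)$. The probability of first hitting $\partial\Lambda(z,R)$ at a specified vertex has increments $O(R^{-2})$ there.

The first lemma is a form of Schramm's chaining argument [18].

**Lemma 1.** *Consider a uniform forest rooted at a set $S\subset\mathbb Z^2$ with finite complement.*

*(a) Let $0<\delta\le\rho\le1$ and let $K$ have diameter at most $2R$. Suppose that all components of $S$ have diameter at least $\delta R$, and that every vertex within $\rho R$ of $K$ is within $\delta R$ of $S$. With probability at least $1-C\delta^{-2}e^{-c\rho/\delta}$, the path to $S$ from every vertex of $K$ stays within $\rho R$ of that vertex.*

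*(b) Suppose that all components of $S$ have diameter at least $R$, and that $S$ meets $\Lambda(z,b)$, where $1\le b\le R$. With probability at least $1-C(b/R)^c$, all paths to $S$ from $\Lambda(z,b)$ stay in $\Lambda(z,R)$.*

*Proof.* (a) Let $K_j$ be the $2^{-j/2}\rho R$-neighbourhood of $K$. For $j=1,2,\dots$, run Wilson's algorithm from a $2^{-j}\delta R$-net of $K_j$ with at most $C4^j\delta^{-2}$ points. Stop when the net contains $K$.

A walk in round $j$ remains in $K_{j-1}$ until it has moved distance $(\sqrt2-1)2^{-j/2}\rho R$. While there, it is within $2^{1-j}\delta R$ of the explored set. So it moves that distance without being absorbed with probability at most $C\exp(-c2^{j/2}\rho/\delta)$. These distances sum to $\rho R$, and a union bound finishes the proof.

(b) First run branches from a $\delta b$-net of $\Lambda(z,2b)$. By the Beurling estimate they all stay in $\Lambda(z,R)$, except with probability $C\delta^{-2}(b/R)^c$. Then apply (a) to $K=\Lambda(z,b)$ at scale $b$ with $\rho=1$. Take $\delta$ to be a small power of $b/R$. ∎

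Given an edge set and a box $\Lambda$, a *primal cluster* is a component of the edge set restricted to $\Lambda$. A *dual cluster* is a maximal set of unit faces of $\Lambda$ connected across absent edges. The next lemma gives the multi-arm bounds we need. Its use of a free inner boundary and a wired outer boundary follows [1].

**Lemma 2.** *Let $T$ be the UST of a finite connected subgraph of $\mathbb Z^2$ containing $\Lambda=\Lambda(z,R)$, and let $1\le b\le R$. Conditionally on $T$ outside $\Lambda$, the box $\Lambda(z,b)$ meets two or more primal clusters of $\Lambda$ with probability at most $C(b/R)^c$, and three or more with probability at most $C(b/R)^2$. The same bounds hold for dual clusters.*

*Proof.* The absent edges form a UST of the dual graph, so it suffices to treat primal clusters. We may assume $b\le R/10$. The events are decreasing, so by monotonicity we may replace $T$ by the uniform forest rooted at $\partial\Lambda$. For the first bound, reveal the branch from $z$ and apply Lemma 1(b) with radius $R/2$.

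For the second bound, let $A$ be $\Lambda$ with the vertices strictly inside $\Lambda(z,b)$ removed. If three clusters meet $\Lambda(z,b)$, the inner boundary of $A$ is joined within $A$ to three distinct roots. This event is increasing, so we may pass to the uniform forest of $A$ rooted at $\partial\Lambda$.

List the inner boundary counterclockwise as $v_0,v_1,\dots$. By planarity each tree meets it in a cyclic interval. So if three trees meet it, then $v_0,v_i,v_{i+1}$ lie in distinct trees for some $i$.

Let $f_e(v)$ be the probability that the walk on $A$ from $v$ first hits $\partial\Lambda$ at $e$. Fomin's identity [13] states that
$$\det\big(f_{e_j}(u_i)\big)_{i,j\le3}=\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\,\mathbb P\big(u_i\text{ has root }e_{\sigma(i)}\text{ for all }i\big).$$
Disjoint crossings of an annulus preserve cyclic order. Hence, when both triples are counterclockwise, only even permutations contribute. Take $(u_1,u_2,u_3)=(v_0,v_i,v_{i+1})$, sum over $i$ and over triples of roots, and expand along the first row. Since $\sum_e f_e(v_0)=1$, the desired probability is at most
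$$CR^2\max_{e,e'}|\langle f_e,f_{e'}\rangle|,\qquad \langle f,g\rangle=\sum_i\big(f(v_i)g(v_{i+1})-f(v_{i+1})g(v_i)\big).$$

The form $\langle f,g\rangle$ is unchanged by adding constants to $f$ or $g$. If $f$ and $g$ vanish on $\partial\Lambda$, it equals minus the sum of the analogous expressions around the unit faces of $A$. It is then at most $C\|\nabla f\|_2\|\nabla g\|_2$ in absolute value. So it suffices to show that $f_e$ agrees on the inner boundary, up to a constant, with a function that vanishes on $\partial\Lambda$ and has energy $O(b^2R^{-4})$.

Let $f_e^0$ be the corresponding hitting probability in the full box. The function $u=f_e-f_e^0$ vanishes on $\partial\Lambda$. Its Laplacian in $A$ is supported on the inner boundary, is $O(R^{-2})$ there, and sums to zero. These sources can be cancelled by a flow of size $O(R^{-2})$ per edge in $\Lambda(z,2b)$: send each source straight outward, deposit a fraction $1/b$ of it on each of the next $b$ concentric cycles, and cancel along each cycle. By Thomson's principle, $u$ has energy $O(b^2R^{-4})$.

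Now use the function $u+\chi\cdot(f_e^0-f_e^0(z))$, where $\chi$ decreases linearly from $1$ on $\Lambda(z,b)$ to $0$ outside $\Lambda(z,2b)$. ∎

## 3. Smoothness of the tree sizes

Fix $0<d<1/100$. A *frame* consists of:

- a connected induced subgraph $H\subseteq G$ and a lattice rectangle $B\subseteq H$;
- for each $i\le k$, a vertex $x_i\in B$ at distance at least $dn$ from $\partial B$, and a vertex $y_i\in H$ with $|x_i-y_i|\ge dn$;
- a set $S$ that is either empty or, if $B=H=G$, a square of side at most $dn$ at distance at least $dn$ from every $x_i$.

Let $\mathcal F$ be the set of $k$-forests of $H$ in which $x_i$ and $y_i$ have colour $i$ for all $i$. Constants in this section depend only on $k$ and $d$. In particular, $H$ is arbitrary outside $B$.

**Lemma 3.** *Let $T$ be the UST of $H$. For every $\mathcal F'\subseteq\mathcal F$,*
$$|\mathcal F'|\le C\tau(H)\,\mathbb P(T\text{ contains a member of }\mathcal F').$$

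*Proof.* Fix disjoint paths $\gamma_i$ from $x_i$ to $y_i$. Let $H'$ be $H$ with each path contracted, and let $H''$ be $H'$ with these $k$ vertices identified. The members of $\mathcal F$ containing the paths correspond to the spanning trees of $H''$.

We claim that $R_{H'}(\gamma_1,\gamma_i)\le9/d$. Take a function equal to $0$ on $\gamma_1$ and $1$ on $\gamma_i$, and let $\xi$ be its energy in $B$. Each path meets at least $dn$ rows or at least $dn$ columns of $B$. So it meets a line of energy at most $\xi/(dn)$, along which the function varies by at most $\sqrt{\xi/d}$. If the two lines are parallel, join them by a perpendicular line with the same property. Thus $1\le3\sqrt{\xi/d}$, proving the claim.

It follows that $\tau(H'')\le C\tau(H')$. By monotonicity, the number of members of $\mathcal F'$ containing the paths is therefore at most $C$ times the number of spanning trees of $H$ that contain both the paths and some member of $\mathcal F'$. Sum over the paths, noting that a spanning tree determines them. ∎

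The *anchors* of a frame are the $x_i$, the $y_i$, the vertices of $S$, and all vertices of $H$ not in the interior of $B$. The *skeleton* of $F\in\mathcal F$ consists of the anchors and all paths of $F$ between anchors. Throughout, $\theta\in[-\pi,\pi]^{k-1}\times\{0\}$ and $|\theta|=\max_i|\theta_i|$.

**Proposition 4.** *For every frame and every $\theta$,*
$$\sum_{\sigma}\Big|\sum_{F\in\mathcal F\text{ with skeleton }\sigma}e^{\mathrm i\theta\cdot s(F)}\Big|\le C\tau(H)\,e^{-cn\sqrt{|\theta|}}.$$

*Proof.* As in local limit theorems for Gibbs fields [11], we condition so that the sizes become sums of independent terms. The main task is to show that many of the terms are nondegenerate.

We choose small constants $p\gg\delta_0\gg\delta\gg\delta_1\gg c_0$, in that order, and then a large even integer $\ell_0$. Assume $\theta\ne0$. If $|\theta|\le\ell_0^{-2}$, let $\ell$ be the largest even integer not exceeding $|\theta|^{-1/2}$. Otherwise let $\ell=\ell_0$. It suffices to prove the bound $C\tau(H)e^{-cn/\ell}$. Since $|\mathcal F|\le C\tau(H)$, we may assume that $n/\ell$ is large.

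Split the colours into two nonempty groups, *red* and *blue*, so that $\theta_i$ and $\theta_j$ are at distance at least $|\theta|/k$ modulo $2\pi$ whenever $i$ is red and $j$ is blue. This is possible because $\theta_k=0$. Call a set *mixed* if it contains both red and blue vertices.

**Step 1: independent tiles.** Tile the plane by closed lattice squares of side $\ell$. Retain the tiles that lie in $B$ and have no anchor in their interior. The *core* of $F$ consists of all vertices outside the interiors of these tiles, together with all paths of $F$ between such vertices. The core determines the skeleton.

Let $F$ be uniform in $\mathcal F$. Given the core, the rest of $F$ is a uniform forest rooted at the core, independently in different tiles. Let $Y_Q$ be the sum of $\theta_{\mathrm{colour}(v)}$ over the interior of a tile $Q$, and put $\varphi_Q=\mathbb E[e^{\mathrm iY_Q}\mid\text{core}]$. The left side of the proposition is at most
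$$\sum_{F\in\mathcal F}\prod_Q|\varphi_Q|.\tag{2}$$

A *link* is the segment joining the centres of two adjacent tiles. On each link place $O(1/\delta)$ *marks*, at distance at least $\delta_0\ell$ from its midpoint $o$. Choose them so that every edge of the link lies in $\Lambda(o,2\delta_0\ell)$ or in $\Lambda(z,\delta\ell)$ for some mark $z$.

Let $h(v)$ be the probability that $v$ is red, given the core. A mark $z$ is

- *calm* if the core has at most one colour in $\Lambda(z,3\delta\ell)$;
- *undecided* if each of $h$ and $1-h$ is at least $c_0$ somewhere in $\Lambda(z,2\delta\ell)$.

A tile is *active* if it has a calm, undecided mark $z$ for which $\Lambda(z,\delta\ell)$ is mixed with positive conditional probability. This depends only on the core.

**Step 2: an active tile has $|\varphi_Q|\le1-c$.** Let $z$ be the mark in the definition. The function $h$ is harmonic off the core and constant on the core near $z$. Hence
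$$|h(u)-h(v)|\le C\big(|u-v|/(\delta\ell)\big)^c\qquad\text{on }\Lambda(z,5\delta\ell/2).\tag{3}$$
Indeed, use the Beurling estimate if the core is within $\sqrt{|u-v|\delta\ell}$ of $u$, and the gradient estimate otherwise. Since $z$ is undecided, (3) gives a box $\Lambda'$ of radius $c\ell$ on which $c_0/4\le h\le1-c_0/4$. This box misses the core.

*Small frequencies.* Suppose $|\theta|\le\ell_0^{-2}$. Adding a branch of colour $i$ can only lower the probability that a vertex has a different colour $j$. So the indicators of "$u$ has colour $i$" and "$v$ has colour $j$" have nonpositive covariance. Consequently, the indicators of "$u$ is red" and "$v$ is red" have nonnegative covariance.

For $u,v$ in the central quarter of $\Lambda'$, the latter covariance is at least $c$. To see this, note that the walk from $v$ hits the branch from $u$ inside $\Lambda'$ with probability at least $c$. From the hitting point it would have ended at a blue root with probability at least $c_0/4$. So revealing a red branch from $u$ raises $h(v)$ by at least $c$.

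Thus the number of red vertices in $Q$ has variance at least $c\ell^4$. If $N_i$ counts the vertices of colour $i$ in $Q$, then
$$\operatorname{Var}Y_Q=-\sum_{i<j}(\theta_i-\theta_j)^2\operatorname{Cov}(N_i,N_j)\ge(|\theta|/k)^2\,c\ell^4\ge c.$$
Since $|Y_Q|\le1$, this gives $|\varphi_Q|\le1-c$.

*Large frequencies.* Suppose $|\theta|>\ell_0^{-2}$, so that $\ell=\ell_0$. Some $3\times3$ square that misses the core is mixed with positive probability. This is immediate if the core misses $\Lambda(z,2\delta\ell)$. Otherwise, say $h=0$ on the core there. Then there are neighbours $u,v$ with $h(u)<c_0\le h(v)$, and by (3) the square centred at $v$ misses the core.

Take a forest in which this square is mixed. The paths to the core from a red and a blue vertex, after their last visits to the square, give two disjoint paths from its boundary 8-cycle to the core. Split the cycle into two arcs of four vertices, one containing the start of each path. Extend these arcs and paths to a rooted forest covering everything except the centre of the square. The centre can now be attached to either arc.

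We obtain two outcomes, each of probability at least $4^{-\ell_0^2}$, whose values of $Y_Q$ differ by $\theta_i-\theta_j$ with $i$ red and $j$ blue. Again $|\varphi_Q|\le1-c$.

**Step 3: two rare defects.** Call a link *bad* for an edge set if either

- $\Lambda(o,2\delta_0\ell)$ meets two primal clusters of $\Lambda(o,\ell/2)$, or
- for one of its marks $z$, the box $\Lambda(z,4\delta\ell)$ meets three dual clusters of $\Lambda(z,\delta_0\ell/2)$.

By Lemma 2, conditionally on the UST of $H$ outside $\Lambda(o,\ell)$, the link is bad with probability at most $C\delta_0^c+C\delta^{-1}(\delta/\delta_0)^2\le p$.

If a link is not bad for $F$, all its marks are calm. Indeed, core vertices of two colours near $z$ would lie on two disjoint crosscuts of $\Lambda(z,\delta_0\ell/2)$, and these separate three dual clusters near $z$.

Call a tile *surprising* if it has a mark $z$ that is not undecided although $\Lambda(z,\delta\ell)$ is mixed in $F$. Given the core, these events are independent. We claim that each has probability at most $p$.

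Suppose, say, that $h<c_0$ on $\Lambda(z,2\delta\ell)$. Reveal the branches from a $\delta_1\ell$-net of this box. They are all blue except with probability $C(\delta/\delta_1)^2c_0$. By Lemma 1(a), all of $\Lambda(z,\delta\ell)$ then attaches inside $\Lambda(z,2\delta\ell)$, and so is blue, except with probability $C(\delta/\delta_1)^2e^{-c\delta/\delta_1}$. Summing over the marks proves the claim.

These definitions give the following implication. *If a link contains a mixed edge, is not bad, and touches no surprising tile, then one of its two tiles is active.*

**Step 4: there are many active tiles.** Join a red $x_i$ to a blue $x_j$ by a lattice path at distance at least $dn/2$ from $\partial B\cup S$. This path contains a mixed edge. The dual edges separating red from blue contain a path from that edge to distance $dn/4$. Otherwise they would contain a cycle through that edge enclosing a whole tree of $F$ of diameter less than $dn$.

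Call two links adjacent if they border a common square of the grid formed by the links. The dual path crosses a connected set of $m=\lfloor dn/(10\ell)\rfloor$ links. All but $O(k)$ of them join retained tiles. There are at most $C(n/\ell)^2C_1^m$ connected sets of $m$ links, where $C_1$ is absolute.

Fix such a set. Given the core, the probability that $m/3$ of its links touch surprising tiles is at most $4^mp^{m/12}$. The probability that $m/4$ of its links are bad for the UST is at most $2^mp^{c_1m}$, with $c_1$ absolute, since a fixed proportion of them have disjoint boxes $\Lambda(o,\ell)$.

A spanning tree containing $F$ has just $k-1$ additional edges. So if $m/3$ links are bad for $F$, at least $m/4$ are bad for that tree. Choose $p$ small, take a union bound over the sets, and apply Lemma 3. All but $C\tau(H)e^{-cm}$ members of $\mathcal F$ then have at least $cm$ active tiles. Step 2 and (2) complete the proof. ∎

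**Corollary 5.** *If membership of $\mathcal F'\subseteq\mathcal F$ depends only on the skeleton, then for every $a$,*
$$\#\{F\in\mathcal F':s(F)=a\}\le C\,\tau(H)\,N^{-(k-1)}\;\mathbb P(T\text{ contains a member of }\mathcal F')^{1/2}.$$

*Proof.* Bound $|\sum_{F\in\mathcal F'}e^{\mathrm i\theta\cdot s(F)}|$ by the geometric mean of the bounds in Lemma 3 and Proposition 4. Apply Fourier inversion, using $\int e^{-cn\sqrt{|\theta|}}d\theta\le CN^{-(k-1)}$. ∎

## 4. Islands of exactly prescribed size

We first show that Wilson's algorithm can be steered to an approximate target size.

**Lemma 6.** *Fix $d_0,c_1,\eta>0$. Consider a uniform forest rooted at $S=\mathbb Z^2\setminus U$, where $U\subseteq G$. Suppose that the roots are coloured red and blue and that all components of $S$ have diameter at least $d_0n$. Let $K\subseteq U$ be at distance at least $d_0n$ from $S$, with each vertex of $K$ red with probability in $[c_1,1-c_1]$. Let $X$ count the red vertices of $U$. Then*
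$$\mathbb P(|X-t|\le\eta N)\ge c\qquad\text{whenever }|U\setminus K|+\eta N\le t\le|K|-\eta N.$$

*Proof.* Choose small constants $\xi\gg\rho\gg\delta$ with $\xi<c_1$. During the exploration, let $h(v)$ be the conditional probability that $v$ is red, and put $\bar X=\sum_{v\in U}h(v)$.

Call a branch *short* if it starts within $\delta n$ of the explored set and stays within $\rho n$ of its start. By the Beurling estimate, a branch starting this close to the explored set is short with probability at least $1-\xi/2$. By the same estimate, a short branch changes $h$ by at most $C\rho^c$ at distances exceeding $\sqrt\rho\,n$ from its start. It therefore changes $h$ by at most $C\rho^cN\le\eta N/2$ in $\ell^1$.

Say that red *can grow* if some vertex at distance at least $\delta n$ from the explored set has $h\ge\xi$. By optional stopping, there is then such a vertex at distance exactly $\delta n$. Its branch is short and red with probability at least $\xi/2$. Define growth of blue symmetrically.

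Use the following policy. If $\bar X<t$, try to add a short red branch in this way. Otherwise try to add a short blue branch. Stop when the required colour cannot grow. The starting points are $\delta n$-separated, so there are at most $C\delta^{-2}$ attempts. With probability at least $c$ they all succeed.

Suppose they do, and that we stop because red cannot grow. The blue case is symmetric. Some blue branch must have been added. Otherwise $h\ge c_1$ on $K$, so every vertex of $K$ is within $\delta n$ of the explored set, and all explored vertices near $K$ are red. The Beurling estimate would then give $\bar X\ge|K|-C(\delta/d_0)^cN>t$, a contradiction. Just before the last blue step we had $\bar X\ge t$, and red steps increase $\bar X$. Hence $|\bar X-t|\le\eta N/2$ at the end.

Finally we bound the remaining variance. If $u$ is at distance at least $\delta n$ from the explored set, then $h(u)<\xi$, so $|\operatorname{Cov}(\mathbf 1_{u\text{ red}},X)|\le\xi N$. Otherwise, revealing the branch from $u$ shows that this covariance is at most $(\xi+C\rho^c)N$. Thus $\operatorname{Var}X\le(\xi+C\rho^c)N^2$, and Chebyshev's inequality finishes the proof. ∎

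From now on, place $G$ in the unit square at the points $((i-\frac12)/n,(j-\frac12)/n)$. For planar regions, $|D|$ denotes area. Lattice distances are still measured in lattice steps.

A *patch* is a closed region $D\subset(0,1)^2$ bounded by a simple axis-parallel polygon. Let $D_n$ be its set of vertices, and let $\partial D_n$ be those with a neighbour outside $D_n$. For nonempty $I\subseteq D_n\setminus\partial D_n$, put
$$\omega_D(I)=\frac{\tau(I)\,\tau(D_n\setminus I)}{\tau(D_n)}.$$
We call $I$ an *island* in $D$ if $\omega_D(I)>0$.

Fix one edge leaving $I$. Then $\omega_D(I)$ is the probability that the UST of $D_n$ uses no other edge leaving $I$. This event is decreasing, so monotonicity gives $\omega_D(I)\le\tau(I)\tau(U\setminus I)/\tau(U)$ for every connected $U\supseteq D_n$. By iteration, islands $I_1,\dots,I_j$ in disjoint patches contained in a connected set $U$ satisfy
$$\prod_{l\le j}\omega_{D_l}(I_l)\le\frac{\tau(U\setminus\bigcup_l I_l)\prod_l\tau(I_l)}{\tau(U)}.\tag{4}$$

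**Proposition 7.** *Fix a patch $D$ and $\kappa>0$. For every integer $a$ with $\kappa N\le a\le(|D|-\kappa)N$,*
$$\sum_{|I|=a}\omega_D(I)\ge c/N.$$

*Proof.* We must find $c\tau(D_n)/N$ two-tree forests of $D_n$ in which $\partial D_n$ is blue and the red tree has $a$ vertices. We will write the red size as a sum of two independent terms. One has a smooth law, and the other can be steered by Lemma 6.

**Geometry.** Take a square $E\subset D$ of side $e$, where $e^2<\kappa/10$, that meets $\partial D$ exactly in its bottom side. Let $z$ be its centre. Take a compact set $K\subset\operatorname{int}D\setminus E$, a finite union of squares, with $|D\setminus K|<\kappa/4$. For a constant $b\ll e$, put, in lattice units,
$$B=\Lambda(z,bn),\quad x_1=z+(0,bn/2),\quad x_2=z-(0,bn/2),\quad y_1=z+(0,en/4).$$
The *red tube* is the $bn/10$-neighbourhood of the segment $x_1y_1$. The *blue tube* is the same neighbourhood of the vertical segment from $x_2$ down to a vertex $y_2\in\partial D_n$.

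Let $D'\subset\operatorname{int}D$ be a patch whose interior contains $K$ and the red tube. We also require it to contain routes from $K$ to $y_1$ that avoid the blue tube and $\Lambda(z,en/8)$.

**The blue seed.** Let $\sigma$ be the smallest subtree of the UST of $D_n$ containing $\partial D_n$. We claim that $\sigma$ avoids $D'$ with probability at least $c$.

Generate the dual tree by Wilson's algorithm, rooted at the outer face. Run one branch from a face in $D'$. Then run branches from a fine net, of fixed cardinality, in a small neighbourhood of $D'$. Each of these walks hits the explored branches before the outer face with probability at least $c$, since it can travel to the first starting face and circle it. By Lemma 1(a), all faces near $D'$ then attach locally with probability at least $1/2$.

On this event, those faces are joined in the dual tree without using the outer face. The two faces beside an edge of $\sigma$ cannot be joined in this way. This proves the claim.

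**The red seed.** Fix such a $\sigma$ and put $A=D_n\setminus\sigma$. Let $L_A$ be the principal submatrix of the Laplacian of $\mathbb Z^2$ indexed by $A$. Exactly $\det L_A$ spanning trees give rise to $\sigma$. For a path $\gamma$ from $x_1$ to $y_1$ in the red tube $R$, there are $\det L_{A\setminus\gamma}$ two-tree forests with $\sigma$ blue and $\gamma$ red.

Jacobi's identity, the positive semidefinite inequality $(L_A^{-1})_R\succeq L_R^{-1}$, and the expansion of a cofactor over paths give
$$\sum_\gamma\frac{\det L_{A\setminus\gamma}}{\det L_A}=\sum_\gamma\det(L_A^{-1})_\gamma\ \ge\ \sum_\gamma\det(L_R^{-1})_\gamma=L_R^{-1}(x_1,y_1)\ge c.$$
So we have at least $c\tau(D_n)$ forests. Given $\sigma$ and $\gamma$, they are generated by Wilson's algorithm.

With probability at least $c$, the branch from $x_2$ stays in the blue tube and so is blue. Next reveal the branches from $\partial B$. By Lemma 1(b) and the choice of $b$, they all stay in $\Lambda(z,en/10)$ with probability at least $1/2$. Let $\mathcal S$ be the explored forest at this stage. At least $c\tau(D_n)$ forests have an $\mathcal S$ with all these properties.

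**The smooth term.** Put $U=D_n\setminus(\mathcal S\cup B)$. Let $X$ and $Y$ count the red vertices inside and outside $U$, respectively. Given $\mathcal S$, they are independent, and $0\le Y\le\kappa N/9$. Let $\varphi_{\mathcal S}$ be the conditional characteristic function of $Y$.

Apply Proposition 4 to the frame $(D_n,B,x_i,y_i)$ with two colours. Its skeleton determines $\mathcal S$ and $X$, and agrees with $\mathcal S$ inside $B$. So the average of $|\varphi_{\mathcal S}(\theta)|$ over our forests is at most $Ce^{-cn\sqrt{|\theta|}}$. By Markov's inequality, at least half of them satisfy
$$\int_{-\pi}^{\pi}|\theta|\,|\varphi_{\mathcal S}(\theta)|\,d\theta\le C/N^2.$$

Fix such an $\mathcal S$. By Fourier inversion, the probability mass function of $Y$ has increments at most $C/N^2$. Its maximum, attained at some $y_0$, is at least $1/N$. Hence, for a constant $0<\eta<\kappa/4$,
$$\mathbb P(Y=y\mid\mathcal S)\ge\frac1{2N}\qquad\text{whenever }|y-y_0|\le\eta N.$$

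**The steered term.** The set $K$ is at distance at least $cn$ from $\mathcal S\cup B$. A walk from $K$ can reach $\partial D_n$ while avoiding $E$, in which case it ends at a blue root. It can also follow a route in $D'$ to the vicinity of $y_1$ and circle $y_1$, in which case it ends at a red root. Both events have probability at least $c$.

Lemma 6 with $t=a-y_0$ now gives $\mathbb P(|X-t|\le\eta N\mid\mathcal S)\ge c$. By independence, $\mathbb P(X+Y=a\mid\mathcal S)\ge c/N$. ∎

Let $\nu_{D,a}$ be the law on islands of size $a$ proportional to $\omega_D$. Proposition 7 says that
$$\nu_{D,a}(I)\le CN\,\omega_D(I).\tag{5}$$
Below, patches always come from finite families that do not depend on $n$, so the constant in (5) is uniform.

## 5. Counting, and the geometry of a typical plan

Fix $\beta>0$ and put $\kappa=\beta/(10k)$. In Sections 5 and 6, $a$ is a size vector with all $a_i\ge\beta N$, and $\pi_a(P)=\prod_i\tau(P_i)/Z_a$ is the spanning tree distribution on partitions with sizes $a$.

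Choose $\alpha_i\in\kappa\mathbb Z$ with $a_i/N+\kappa\le\alpha_i\le a_i/N+2\kappa$. There are boundedly many possible vectors $\alpha$. A *layout* is a tuple of disjoint patches $D_1,\dots,D_{k-1}$ with $|D_i|>\alpha_i$. Its *island law* draws independent islands $I_i\sim\nu_{D_i,a_i}$ and gives all remaining vertices to district $k$.

Since $\sum_{i<k}(\alpha_i+\kappa)<1$, we may fix for each $\alpha$ a *standard layout* consisting of rectangles with $|D_i|<\alpha_i+\kappa$. Let $\nu_a$ be its island law.

**Proposition 8.** *We have $Z_a=\Theta(\tau(G)N^{-(k-1)})$. Moreover, there is $d=d(\beta)>0$ such that every event $\mathcal E$ determined by the colours in a square $S$ of side at most $dn$ satisfies*
$$\pi_a(\mathcal E)\le C\,\mathbb P(\text{the UST of }G\text{ contains a }k\text{-forest in }\mathcal E)^{1/2}.\tag{6}$$

*Proof.* For the lower bound on $Z_a$, sum (4), with $U=G$, over islands in the standard layout, and apply Proposition 7.

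Take $d$ small compared with $\beta$. For every forest with sizes $a$, a proportion at least $c$ of all tuples $(x_i,y_i)_{i\le k}$ form a frame with $B=H=G$ and the given $S$, and have $x_i,y_i$ of colour $i$. In each such frame, $\mathcal E$ depends only on the skeleton. Average Corollary 5 over the tuples. With $S=\varnothing$ and no event, this gives the upper bound on $Z_a$. In general, dividing by the lower bound gives (6). ∎

*Proof of Theorem B.* It remains to show that $G$ has $\Theta(\tau(G)N^{k-1})$ $k$-forests. The upper bound holds because each arises by deleting $k-1$ edges from a spanning tree.

By monotonicity applied to a $3\times3$ square, each interior vertex is a leaf of the UST with probability at least $c$. By convexity, there are at least $c\tau(G)N^{k-1}$ ways to choose a spanning tree and detach $k-1$ leaves. Each forest arises from at most $4^{k-1}$ such choices. ∎

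By (4), (5) and Proposition 8,
$$\text{the island law of any fixed layout is at most }C\pi_a.\tag{7}$$

We now describe typical partitions. For dyadic $r$, the *$r$-cells* are the half-open squares of the grid $r\mathbb Z^2$. A cell is *pure* if all its vertices have one colour. Fix dyadic scales $q\gg r\gg r'$. A *port* between colours $i$ and $j$ is a $5\times5$ block of $q$-cells containing only these two colours, with a pure $r$-cell of each colour in its central $3\times3$ block. A partition is *regular* if:

- **(R1)** the impure $r$-cells have total area at most $\kappa$;
- **(R2)** the ports connect all $k$ colours;
- **(R3)** any two pure $r$-cells of the same colour are joined by a chain of side-adjacent pure $r'$-cells of that colour.

**Proposition 9.** *For every $\varepsilon>0$ there are $q,r,r'$, independent of $n$ and $a$, such that $\pi_a(\text{regular})\ge1-\varepsilon$.*

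*Proof.* Cover the unit square by a fixed number $J$ of overlapping squares of side $d$, so that every sufficiently small block lies in one of them. We apply (6) in each.

**(R1) and (R2).** Call a $q$-cell *crowded* if its $5\times5$ block contains three colours. Fix a small $\rho>0$, and consider any $k$-forest contained in the UST. Ignore the cells within $2\rho n$ steps of the boundary. The cells within $2\rho n$ of the $k-1$ deleted edges occupy $O(k\rho/q)$ rows and columns. The block of any other crowded cell meets three primal UST clusters in a box of radius $\rho n$. By Lemma 2, the expected number of such blocks is at most $q^{-2}\cdot C(q/\rho)^2=C/\rho^2$.

By Markov's inequality and (6), the following holds with $\pi_a$-probability tending to $1$ as $q\to0$. All crowded cells not near the boundary lie in a set of $O(kJ\rho/q)$ rows, and also in a set of $O(kJ\rho/q)$ columns. Call these rows and columns, and those near the boundary, *excluded*. Choose $\rho$ so that their total area is less than $\beta/4$, and then fix $q$.

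Similarly, an impure $r$-cell at distance more than $2\sqrt r\,n$ from the boundary and from the deleted edges meets two primal UST clusters in a box of radius $\sqrt r\,n$. The expected area of such cells is at most $Cr^c$, and the other cells have area $O(\sqrt r)$. By (6), for small $r$ the impure cells have total area less than $\min(\kappa,q^2/2)$ with high $\pi_a$-probability. This gives (R1), and shows that every $q$-cell contains a pure $r$-cell.

Now split the colours into any two nonempty groups. Each group has a pure $r$-cell whose $q$-cell lies in no excluded row or column. Join these two $q$-cells by an L-shaped path, which contains no crowded cell. Along it we find two equal or adjacent $q$-cells containing pure cells from opposite groups. The block about either one is a port between the groups. This proves (R2).

**(R3).** Let $Y_i$ be the number of two-tree forests of $P_i$ with both trees of size at least $c_2r^2N$, divided by $\tau(P_i)$. Here $c_2$ is a small absolute constant. The quantity $Z_a\,\mathbb E_{\pi_a}Y_i$ counts $(k+1)$-forests of $G$ with at most $N$ possible size vectors. Proposition 8, for $k$ and for $k+1$, gives $\mathbb E_{\pi_a}Y_i\le C(r)$. So with high probability all the $Y_i$ are at most a constant $C(r,\varepsilon)$.

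Let $Q,Q'$ be distinct pure $r$-cells in $P_i$, and let $Q_0,Q_0'$ be the concentric boxes of radius $rn/4$. Condition the UST of $P_i$ on its edges in $Q_0$ and $Q_0'$. By Lemma 2, with probability at least $1/2$ each box has a cluster of at least $c_2r^2N$ vertices.

Contract the revealed present edges and delete the revealed absent edges. In the resulting graph, the number of two-tree forests separating the two large clusters equals the number of spanning trees times the resistance between the clusters. That resistance is at least $R_{P_i}(Q_0,Q_0')$, since wiring each box completely can only lower it. Summing over the revealed configurations gives
$$R_{P_i}(Q_0,Q_0')\le2Y_i.\tag{8}$$

Suppose no chain of pure $r'$-cells joins $Q$ and $Q'$ in $P_i$. Then they are separated by a circuit of $r'$-cells, consecutive cells sharing at least a corner, each of which contains a lattice point outside $P_i$. Join these points in order by lattice paths of length $O(r'n)$, called *connectors*. The resulting closed walk has winding numbers of different parity about the centres of $Q$ and $Q'$.

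The set $\mathbb Z^2\setminus P_i$ is a union of $k$ connected sets: the other districts and the exterior of $G$. Join each chosen point to a base point of its set, within that set. The connectors now form a closed walk in a multigraph on $k$ vertices. Decompose it into simple cycles. Winding numbers add, so one of the cycles still separates the two centres.

Thus every path in $P_i$ from $Q_0$ to $Q_0'$ meets one of at most $k$ specified connectors. These are at distance at least $rn/5$ from $Q_0\cup Q_0'$. Give an edge at distance $t\le rn/10$ from their union the length $1/(r'n+t)$, and give all other edges length $0$. Every such path has length at least $c\log(r/r')$, while the squared lengths sum to at most $Ck\log(r/r')$. The extremal length bound gives
$$R_{P_i}(Q_0,Q_0')\ge c\log(r/r')/k.$$
For small $r'$ this contradicts (8). ∎

## 6. Routing through islands

A *move* changes at most two districts. We need one geometric lemma, a version of Moser's deformation trick.

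**Lemma 10.** *Any two layouts with the same $\alpha$ are joined by a finite sequence of layouts in which one patch changes at a time.*

*Proof.* First ignore the areas. Shrink each disc within itself to a tiny square, move the squares without collisions, and expand them into the target discs. This gives a continuous family of disjoint closed topological discs $D_i(t)$, $0\le t\le1$.

Since $\sum_{i<k}\alpha_i<1$, for each $t$ some positive continuous probability density on the square gives the interior of every $D_i(t)$ mass greater than $\alpha_i$. This condition is convex in the density and open in $t$. A partition of unity therefore gives a continuous family $\rho_t$ of such densities with $\rho_0=\rho_1=1$.

Let $\Phi_t(x,y)$ have as coordinates the distribution function of $x$ and the conditional distribution function of $y$ given $x$, under $\rho_t$. This is the Knothe–Rosenblatt map. It is a homeomorphism of the square that sends $\rho_t$ to Lebesgue measure. It is continuous in $t$ and is the identity at $t=0,1$.

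So the discs $\Phi_t(D_i(t))$ have interiors of area greater than $\alpha_i$, and by compactness they are uniformly separated. Discretize time finely and update one disc at a time. Finally, replace each intermediate disc by a patch inside it of area greater than $\alpha_i$. ∎

Here and below we use that a connected open set $O\subseteq(0,1)^2$ contains patches of any area in $(0,|O|)$. To construct one, take a side-connected union of small squares, shrink the squares, and join them by thin corridors along a spanning tree.

**Proposition 11.** *Fix $\varepsilon>0$ and let $X\sim\pi_a$. On an event $\mathcal R$ that is determined by $X$ and has probability at least $1-\varepsilon$, there is a random sequence of moves $X=X_0,X_1,\dots,X_L$ such that*

1. *$\mathbb P(\mathcal R,\ X_j=y)\le C\pi_a(y)$ for all $j$ and $y$;*
2. *given $X$, the endpoint $X_L$ has law $\nu_a$.*

*The constants $L$ and $C$ depend only on $k,\beta,\varepsilon$.*

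*Proof.* Let $\mathcal R$ be the event that $X=(P_1,\dots,P_k)$ is regular. By (R2), after permuting $1,\dots,k-1$, each colour $j<k$ has a port to one of $k,1,\dots,j-1$. There are boundedly many permutations, so we treat one of them. Put
$$U_j=P_k\cup P_1\cup\dots\cup P_j.$$

**Creating the islands.** By (R1)–(R3), $U_j$ contains a side-connected union of $r'$-cells of area at least $|U_j|/N-\kappa-o(1)$. Choose these unions to increase with $j$, and let $O_j$ be their interiors. Successively choose patches
$$D_j\subset O_j\setminus(D_1\cup\dots\cup D_{j-1}),\qquad\alpha_j<|D_j|<\alpha_j+\kappa.$$
This is possible because the set on the right is open and connected, and has area at least $a_j/N+\beta-3k\kappa>\alpha_j+\kappa$. Make the choices depend only on $\alpha$ and the $O_j$. They then come from a finite family independent of $n$.

At step $j$, merge district $j$ with the current district $k$. Draw $I_j\sim\nu_{D_j,a_j}$ as the new district $j$, and give the rest of the union to district $k$. By (4), the new district $k$ is connected.

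To bound the law of $X_j$, fix $U_j$. The split $(U_{j-1},P_j)$ has a port. For each of the boundedly many possible ports, form a two-colour frame with $H=U_j$ and $B$ the port's block. Take $x_1,y_1$ and $x_2,y_2$ to be opposite corners of its two pure cells. By Corollary 5, the sum of $\tau(U_{j-1})\tau(P_j)$ over the possible splits is at most $C\tau(U_j)/N$. By induction,
$$\sum\tau(P_k)\tau(P_1)\cdots\tau(P_j)\le C\tau(U_j)N^{-j},$$
where the sum is over the subdivisions of $U_j$ that can occur.

Let $y=(I_1,\dots,I_j,P_{j+1},\dots,P_{k-1},P_k')$. This partition determines $U_j$. By the last bound, (4) and (5),
$$\mathbb P(\mathcal R,\ X_j=y)\le\frac{C\tau(U_j)N^{-j}\prod_{j<l<k}\tau(P_l)}{Z_a}\cdot\frac{CN^j\,\tau(P_k')\prod_{l\le j}\tau(I_l)}{\tau(U_j)}=C\pi_a(y).$$

**Moving the islands.** For each layout that can arise above, fix a sequence from Lemma 10 leading to the standard layout. Whenever a patch changes, replace its island by a fresh sample in the new patch. This is a move involving that island and district $k$. Given $X$, each state has the island law of a layout from a fixed finite family. So (7) gives (1), and the last state has law $\nu_a$. Pad with trivial moves to a common length $L$. ∎

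## 7. Proofs of Theorems A and C

Take $\beta=1/(2k)$, and let $\mathcal A$ be the set of legal size vectors. By Proposition 8, each $a\in\mathcal A$ has $\pi$-probability $\Theta(1/|\mathcal A|)$.

For a function $f$ on plans, let $g_{ij}$ be its conditional expectation under $\pi$ given all districts other than $i$ and $j$. Put
$$\psi=\sum_{i<j}|f-g_{ij}|.$$
If $x$ and $y$ differ by a move, then $|f(x)-f(y)|\le\psi(x)+\psi(y)$.

### 7.1 A weak Cheeger inequality

**Lemma 12.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that all $f$ with $|f|\le1$ satisfy*
$$\mathbb E_\pi|f-\mathbb E_\pi f|\le\varepsilon+C_\varepsilon\,\mathbb E_\pi\psi.$$

*Proof.* In this proof, $C_0$ denotes constants depending only on $k$. Put $m_a=\mathbb E_{\nu_a}f$. Summing along the route of Proposition 11 gives
$$\mathbb E_{\pi_a}|f-m_a|\le2\varepsilon+C_\varepsilon\mathbb E_{\pi_a}\psi.\tag{9}$$
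Under exact balance this completes the proof. In general we must compare the $m_a$.

Suppose $a,b\in\mathcal A$ differ only in coordinates $i$ and $j$. Choose disjoint rectangles for the districts other than $i$, large enough for both size vectors. Sample islands for $a$ and for $b$, using the same islands for all districts other than $i$ and $j$. The two plans differ by a move. By (7), their laws are at most $C_0\pi_a$ and $C_0\pi_b$. With (9) this gives
$$|m_a-m_b|\le C_0\varepsilon+C_\varepsilon(\mathbb E_{\pi_a}\psi+\mathbb E_{\pi_b}\psi).\tag{10}$$

For arbitrary $a,b\in\mathcal A$, go from $a$ to $b$ as follows. Transfer from the first coordinate that is too large to the first that is too small, until one of them is correct, and repeat. This takes fewer than $k$ steps.

Every intermediate vector $v$ lies coordinatewise between $a$ and $b$, and at most one coordinate lies strictly between. Both $v$ and $a+b-v$ belong to $\mathcal A$, and together they determine $(a,b)$ up to $k2^k$ choices. So for independent uniform $a$ and $b$, each vector is visited with probability at most $k2^k/|\mathcal A|$.

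Sum (10) along these paths and combine with (9). We obtain $\mathbb E_\pi|f-\mathbb E_\pi f|\le C_0\varepsilon+C_\varepsilon\mathbb E_\pi\psi$. Rescale $\varepsilon$. ∎

### 7.2 Warm starts

The Dirichlet forms of the two chains are
$$\mathcal D_{\rm hb}(f)=\binom k2^{-1}\sum_{i<j}\mathbb E_\pi(f-g_{ij})^2,\qquad\mathcal D_{\rm rev}(f)=\binom k2^{-1}\sum_{i<j}\mathbb E_\pi\big[\lambda(P_i\cup P_j)(f-g_{ij})^2\big].$$

Merging districts $i$ and $j$ produces at most $|\mathcal A|$ size vectors. Apply (1), together with Proposition 8 for $k$ and for $k-1$ (the latter is trivial if $k=2$). For every $u\in(0,1)$,
$$\pi\Big(\lambda(P_i\cup P_j)<\frac u{MN}\Big)\le\frac{2u}N\cdot\frac{C|\mathcal A|\tau(G)N^{-(k-2)}}{c|\mathcal A|\tau(G)N^{-(k-1)}}\le Cu.$$
Choose $u$ small in terms of $\varepsilon$ and $C_\varepsilon$. Lemma 12 and the Cauchy–Schwarz inequality give, for $|f|\le1$,
$$\mathbb E_\pi|f-\mathbb E_\pi f|\le2\varepsilon+C_\varepsilon'\min\Big(\sqrt{\mathcal D_{\rm hb}(f)},\ \sqrt{MN\,\mathcal D_{\rm rev}(f)}\Big).\tag{11}$$

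Both transition operators are reversible with spectrum in $[0,1]$. Start either chain from a $W$-warm law, and let $Wf_t$ be the density at time $t$. Then $0\le f_t\le1$, and the Dirichlet form of $f_t$ is at most $\max_{0\le x\le1}x^{2t}(1-x)\le1/t$. Apply (11) with $\varepsilon/(4W)$ in place of $\varepsilon$. This proves both warm-start assertions of Theorem A.

### 7.3 Typical starting plans

Let $\mathsf P$ be the heat-bath kernel. We first find a set of plans from which the chain has a fixed chance of becoming warm.

If $\Delta\ge k$, let $J_i$ be the set of integers within $\Delta/k$ of $N/k$. Otherwise fix $a\in\mathcal A$ and let $J_i=\{a_i\}$. Every choice of sizes $a_i\in J_i$, for $i<k$, is legal, and $\prod_{i<k}|J_i|\ge c|\mathcal A|$. In fixed, sufficiently large disjoint rectangles, sample $k-1$ independent islands whose sizes are uniform in the $J_i$. By (7), the resulting law $\nu$ has density $\phi=d\nu/d\pi\le C$.

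Take independent $X,Y\sim\nu$, and replace the islands of $X$ by those of $Y$ one at a time. Step $i$ resamples districts $i$ and $k$ according to $\nu$. Its transition probability is that of the corresponding $\pi$-update multiplied by $\phi/\bar\phi_i$, where $\bar\phi_i$ is the conditional expectation of $\phi$ given the other districts.

We have $\nu(\bar\phi_i<1/(2k))\le1/(2k)$. So for a set of pairs $(x,y)$ of $\nu\otimes\nu$-measure at least $1/2$, all these multipliers are bounded, and $\mathsf P^{k-1}(x,y)\ge c\,\nu(y)$. Hence there is a set $\mathcal G$ with $\nu(\mathcal G)\ge1/4$, and thus $\pi(\mathcal G)\ge c$, such that
$$\mathsf P^{k-1}(x,\cdot)\ge c\,\mu_x\qquad(x\in\mathcal G),\tag{12}$$
where each $\mu_x$ is a $C$-warm probability measure.

We finish by the usual splitting construction. Say that the chain *regenerates* when it uses the component $c\mu_x$ in (12). Start from $X_0\sim\pi$ and proceed in rounds, each consisting of $t_1$ ordinary steps followed by $k-1$ steps in which regeneration is attempted.

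Fix $\xi>0$. As long as the event of no regeneration has probability at least $\xi$, the current state conditioned on this event is $1/\xi$-warm. By Section 7.2, a constant $t_1$ then puts it in $\mathcal G$ with probability at least $\pi(\mathcal G)/2$. So after a bounded number of rounds, the probability of no regeneration is at most $\xi$.

Given $X_0$ and the time of the first regeneration, the state at that time is $C$-warm. A bounded number of further steps brings it within $\xi$ of $\pi$. Therefore, for a constant $t_0$,
$$\mathbb E_{x\sim\pi}\|\mathsf P^{t_0}(x,\cdot)-\pi\|_{\rm TV}\le2\xi.$$
Take $\xi=\varepsilon^2/2$ and apply Markov's inequality. This completes the proof of Theorem A. ∎

### 7.4 The sampler

Let $a_i=N/k$ for all $i$. By (7), the law $\nu_a$ is $C$-warm.

To sample its island in a rectangle $D$, draw a UST of $D_n$ and look for an edge that cuts off an island $I$ of size $N/k$. There is at most one, because distinct such islands would be disjoint and $N/k>|D_n|/2$. Accept with probability $1/|E(I,D_n\setminus I)|$. A trial outputs $I$ with probability exactly $\omega_D(I)$, so by Proposition 7 the expected number of trials is $O_k(N)$.

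Now run $O_{k,\varepsilon}(N)$ proposals of reversible ReCom with $M=1$, and apply Theorem A(2). Truncating the initial trials at a cost of $\varepsilon/3$ in total variation, the whole algorithm uses $O_{k,\varepsilon}(N)$ spanning trees and linear additional work per tree.

By [4], a spanning tree of a graph with $O(N)$ edges can be sampled within distance $N^{-2}$ of uniform in time $O(N\log^2N)$. The accumulated error from this is $o(1)$. The finitely many small values of $n$ are handled by enumeration. This proves Theorem C. ∎
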